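\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\dom}{\mathrm{dom}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BBB}{\mathbb{B}}
\newcommand{\HHH}{\mathbb{H}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\Sys}{\mathbf{B}}
\newcommand{\cccc}{\mathfrak{c}}
\newcommand{\pppp}{\mathfrak{p}}
\newcommand{\dddd}{\mathfrak{d}}
\newcommand{\lv}{[\![}
\newcommand{\rv}{]\!]}

\begin{document}

\title{No $\mathrm{P}$-points under large fragments of Martin's Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}


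\begin{abstract}
We will show that Martin's Axiom for $\sigma$-centered posets can hold below any prescribed regular cardinal while there are no $\mathrm{P}$-points, and in fact no nowhere dense ultrafilters. Assuming $\mathrm{GCH}$, for all uncountable regular $\kappa<\lambda$ we obtain a cofinality-preserving extension in which $\pppp=\add(\NN)=\dddd=\kappa$, $\cccc=\lambda$, and no such ultrafilter exists. To the best of our knowledge, every earlier model without $\mathrm{P}$-points satisfies $\dddd=\omega_1$. In our model no non-principal ultrafilter is completely Baire or countable dense homogeneous as a subspace of $2^\omega$. Taking $\lambda=\kappa^+$ shows that the hypothesis under which Medini and Milovich constructed such ultrafilters cannot be weakened by even one cardinal.
\end{abstract}

\maketitle

Through characteristic functions, every ultrafilter on $\omega$ becomes a subspace of the Cantor set. Medini and Milovich used $\MA(\mathrm{countable})$ to construct non-principal ultrafilters that are completely Baire, that are countable dense homogeneous, and that have a countable dense homogeneous $\omega$-power (see \cite{mm}). In each case, they asked whether this hypothesis is needed. By the results of \cite{marciszewski}, \cite{hh} and \cite{kmz}, each of the three properties characterizes the $\mathrm{P}$-points. So the real problem is to determine how much of Martin's Axiom it takes to produce a $\mathrm{P}$-point.

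Some hypothesis is needed, by a theorem of Shelah (see \cite{wimmers}), who later eliminated the larger class of nowhere dense ultrafilters as well (see \cite{shelah}). Chodounsk\'y and Guzm\'an obtained models without $\mathrm{P}$-points in which $\cccc$ is arbitrarily large (see \cite{cg}, and \cite{cgv} for a simpler proof). All of these are $\omega^\omega$-bounding extensions of models of $\mathrm{CH}$. Hence they satisfy $\dddd=\omega_1$, and even $\MA_{\omega_1}(\mathrm{countable})$ fails in them. In the other direction, $\mathrm{P}$-points exist if $\dddd=\cccc$ (Ketonen, see \cite{ketonen}), and they exist under $\MA_{\omega_1}$ regardless of the value of $\cccc$ (Todorcevic, see \cite{todorcevic}). As far as we know, it was open whether $\dddd>\omega_1$, or even $\pppp>\omega_1$, is enough.

We will prove that no fixed lower bound on $\pppp$ and $\add(\NN)$ is enough (see Theorem \ref{main} and Corollary \ref{cardinals}). The model is obtained by adding a ccc Boolean algebra with small approximations, and then forcing with it. The approximations are defined in Section 2. In Section 3, we will verify the relevant fragment of Martin's Axiom. Section 4 contains the main result and the amalgamation lemma on which it rests. Finally, in Section 5, we will derive the topological consequences and point out what remains open.

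Two ideas are borrowed. Adding a structure by small approximations, and controlling it by amalgamating isomorphic ones, is a method that we know from \cite{bs}. Defeating an ultrafilter by playing many symmetric generic reals against each other is the strategy of \cite{cg}. The main new feature is that our approximations carry a group action. This will allow us to amalgamate them even after arbitrary $\sigma$-centered posets have been forced with.

Given an infinite cardinal $\kappa$, we will actually force the following statement.
\begin{itemize}
\item[$(\ast)_\kappa$] There exist functions $x_\xi:\omega\longrightarrow 2^\omega$ for $\xi<\kappa^+$ such that, for every choice of nowhere dense sets $N_\xi\subseteq 2^\omega$, the set $x_\xi^{-1}[N_\xi]\cap x_\eta^{-1}[N_\eta]$ is finite for some $\xi\neq\eta$.
\end{itemize}

\begin{proposition}\label{star}
Assume that $(\ast)_\kappa$ holds. Then there are no nowhere dense ultrafilters, there are no $\mathrm{P}$-points, and $\dddd\leq\kappa$.
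\end{proposition}
\begin{proof}
A nowhere dense ultrafilter would contain a set of the form $x_\xi^{-1}[N_\xi]$ for every $\xi$, and no two of its elements have finite intersection.

Given a non-principal ultrafilter $\UU$ and $x:\omega\longrightarrow 2^\omega$, let $y$ be the $\UU$-limit of $x$, and set $A_n=\{m:x(m)\upharpoonright n=y\upharpoonright n\}\in\UU$. If $Z$ is a pseudointersection of the $A_n$, then $x[Z]$ has countable closure, hence it is nowhere dense. In particular, every $\mathrm{P}$-point is a nowhere dense ultrafilter.

Finally, assume that $\dddd>\kappa$. We will recursively choose $Z_\xi$ for $\xi<\kappa^+$ so that each $x_\xi[Z_\xi]$ is nowhere dense and all finite intersections of the $Z_\xi$ are infinite, contradicting $(\ast)_\kappa$. At stage $\xi$, define the $A_n$ as above from $x_\xi$ and a non-principal ultrafilter containing the earlier sets. Since there are fewer than $\dddd$ earlier sets, the $A_n$ have a pseudointersection $Z_\xi$ that meets each of their finite intersections in an infinite set (see Proposition 6.24 in \cite{blass}).
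\end{proof}

\section{Notation and Terminology}

For forcing we refer to \cite{kunen}, and for cardinal invariants to \cite{bj} and \cite{blass}. From now on, all ultrafilters are non-principal and on $\omega$. An ultrafilter $\UU$ is \emph{nowhere dense} if for every $x:\omega\longrightarrow 2^\omega$ there exists $Z\in\UU$ such that $x[Z]$ is nowhere dense (see \cite{baumgartner}). A space is \emph{completely Baire} if all of its closed subspaces are Baire. A separable space is \emph{countable dense homogeneous} if any countable dense subset can be mapped onto any other by a homeomorphism of the space.

A subset of a poset is \emph{$n$-linked} if any $n$ or fewer of its elements have a common extension. A poset is \emph{$\sigma$-$n$-linked} if it is a countable union of $n$-linked sets. We will denote by $\MA^\circ_{<\kappa}$ the statement that, for every poset that is $\sigma$-$n$-linked for all $n$ and every family of fewer than $\kappa$ dense sets, some filter meets them all. This class of posets contains the $\sigma$-centered posets and amoeba forcing. Therefore $\MA^\circ_{<\kappa}$ implies $\pppp\geq\kappa$ and $\add(\NN)\geq\kappa$.

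Boolean algebras are not assumed to be complete. We force with the set $\BBB^+$ of non-zero elements of $\BBB$, and we compute Boolean values in the completion of $\BBB$. Automorphisms of $\BBB$ act on the completion and on names as usual. A subalgebra is \emph{regular} if its maximal antichains remain maximal in the larger algebra. The \emph{algebra generated by} a poset $\PPP$ is the subalgebra of its regular open algebra generated by the conditions. Automorphisms of $\PPP$ extend to this algebra, and a complete embedding of $\BBB^+$ into $\PPP$ identifies $\BBB$ with a regular subalgebra of it.

Throughout Sections 2--4, we fix cardinals $\kappa<\lambda$ such that
$$
\kappa\textrm{ is regular and uncountable},\qquad\kappa^{<\kappa}=\kappa,\qquad\lambda^{<\kappa}=\lambda.
$$

Fix a countable group $T$ of homeomorphisms of $2^\omega$ that acts transitively on the non-empty proper clopen sets. Such a group exists because there are only countably many of these sets, and they are all homeomorphic. We will use three immediate consequences of transitivity.
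\begin{itemize}
\item If $C$ and $D$ are proper clopen sets then $C\cap g[D]=\varnothing$ for some $g\in T$.
\item Every orbit of $T$ is dense.
\item Some element of $T$ has no fixed points.
\end{itemize}

Let $\Sigma$ be the countable group of eventually constant sequences $\omega\longrightarrow T$, with the pointwise operation. A \emph{column} is an element of $\lambda\times\omega$. Let $\Gamma$ be the group of all functions $\gamma:\lambda\times\omega\longrightarrow\Sigma$ such that $\gamma(k)=1$ for all but finitely many columns $k$. We will write $\gamma(k,m)$ instead of $\gamma(k)(m)$. Given $a\subseteq\lambda$, let $\Gamma_a$ be the subgroup of those $\gamma$ that are trivial outside of $a\times\omega$, and let $\gamma\mapsto\gamma|a$ be the natural projection of $\Gamma$ onto $\Gamma_a$.

Given a column $k$, $h\in T$ and $i\in\omega$, we will denote by $[k,h,i]$ the element $\gamma$ of $\Gamma$ such that $\gamma(k,m)=h$ for $m\geq i$ and all other values are $1$.

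\section{Basic properties}

In this section, we will define the approximations and study their generic union. We begin with the device that guarantees the countable chain condition.

\begin{definition}
A \emph{site} is either a column or a triple $(c,\alpha,\rho)$, where $c\in[\lambda]^{<\kappa}$, $\alpha<\kappa$ and $\rho\in\Gamma_c$. A column is \emph{over $a$} if it belongs to $a\times\omega$, and a triple is \emph{over $a$} if $c\subseteq a$. A \emph{tag} is a function defined on finitely many sites that sends columns into $\Sigma$ and triples into $\omega\times\omega$. A tag is \emph{over $a$} if every site in its domain is. Tags are \emph{compatible} if their union is a function. The group $\Gamma$ acts on tags by
$$
(\gamma t)(k)=\gamma(k)t(k)\qquad\textrm{and}\qquad(\gamma t)\bigl(c,\alpha,(\gamma|c)\rho\bigr)=t(c,\alpha,\rho).
$$
\end{definition}

\begin{lemma}\label{matching}
Let $R\subseteq a\subseteq\lambda$. Let $s$ and $t$ be tags over $a$ that agree on their common sites over $R$. Then there exists $\sigma\in\Gamma_{a\setminus R}$ such that $s$ and $\sigma t$ are compatible.
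\end{lemma}
\begin{proof}
Set $\sigma(k)=s(k)t(k)^{-1}$ for each column $k\in\dom(s)\cap\dom(t)$. Notice that this value is $1$ if $k$ is over $R$. For each of the finitely many $c\nsubseteq R$ that appear in a triple in $\dom(t)$, pick a column $k_c\in(c\setminus R)\times\omega$ outside of $\dom(s)\cup\dom(t)$ such that $\rho(k_c)=1$ for every $\rho$ that appears in $s$ or $t$. Give $\sigma(k_c)$ a fixed value different from $1$, and let $\sigma$ be trivial on all other columns. Then $s$ and $\sigma t$ agree on their common columns. The triples over $R$ are not moved, while every other triple in $\dom(t)$ is moved outside of $\dom(s)$.
\end{proof}

If $\Gamma$ acts on a set that contains $b$, the \emph{support} of $b$ is the set of all $\xi<\lambda$ such that some element of $\Gamma_{\{\xi\}}$ moves $b$. Observe that $\Gamma_c$ fixes $b$ whenever $c$ is disjoint from the support of $b$.

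\begin{definition}\label{system}
A \emph{system} $\Sys$ consists of the following objects.
\begin{itemize}
\item A set $a\in[\lambda]^{<\kappa}$.
\item A non-trivial Boolean algebra $\BBB$ of size less than $\kappa$, with an action of $\Gamma$ by automorphisms under which $\Gamma_{\lambda\setminus a}$ acts trivially.
\item For all $k\in a\times\omega$ and $m\in\omega$, a homomorphism $C\mapsto x(k,m,C)$ from the clopen algebra of $2^\omega$ into $\BBB$.
\item A set $W$ of fewer than $\kappa$ triples $(b,t,\varepsilon)$, where $b\in\BBB^+$, $t$ is a tag over $a$ and $\varepsilon$ is a positive rational, called the \emph{weight} of the triple.
\end{itemize}
We require the following conditions to be satisfied.
\begin{enumerate}
\item\label{equi} $\gamma\, x(k,m,C)=x(k,m,\gamma(k,m)[C])$ for every $\gamma\in\Gamma$.
\item\label{rec} For every $b\in\BBB^+$, every column $k$ and every $h\in T$, we have $b\wedge[k,h,i]b\neq 0$ for all sufficiently large $i$.
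\item\label{inv} If $(b,t,\varepsilon)\in W$ and $\gamma\in\Gamma$ then $(\gamma b,\gamma t,\varepsilon)\in W$.
\item\label{linked} If finitely many elements of $W$ have compatible tags and total weight less than $1$, then their first coordinates have non-zero meet.
\item\label{dense} For every $b\in\BBB^+$ and $\varepsilon>0$ there exists $(b',t,\varepsilon')\in W$ such that $b'\leq b$ and $\varepsilon'<\varepsilon$.
\item\label{names} Every $b\in\BBB$ is a pair $(c,\alpha)$, where $c$ is the support of $b$ and $\alpha<\kappa$.
\end{enumerate}
Let $\HHH$ be the set of all systems. Declare $\Sys'\leq\Sys$ if $a\subseteq a'$, $\BBB$ is a regular subalgebra of $\BBB'$, the action on $\BBB'$ extends the action on $\BBB$, $x'$ extends $x$, and $W\subseteq W'$.
\end{definition}

The two-element algebra with $a=\varnothing$ shows that $\HHH$ is non-empty. It is enough to check conditions (\ref{rec}) and (\ref{dense}) on a dense subset of $\BBB^+$. Condition (\ref{names}) is only bookkeeping: when extending a system, we can always achieve it by renaming the new elements. We will denote by $\dot{x}_k$ the $\BBB$-name for a function $\omega\longrightarrow 2^\omega$ determined by $\lv\dot{x}_k(m)\in C\rv=x(k,m,C)$.

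\begin{lemma}\label{closed}
Every decreasing sequence in $\HHH$ of length less than $\kappa$ has a lower bound. For every $\xi<\lambda$, the systems such that $\xi\in a$ are dense in $\HHH$.
\end{lemma}
\begin{proof}
The union of a decreasing sequence is a lower bound for it. In fact, each of the conditions (\ref{equi})--(\ref{names}) can be verified inside a single term of the sequence, and each algebra in a chain of regular subalgebras is regular in the union.

Now fix $\Sys$ and $\xi\notin a$. Let $Y$ be the product of copies of $2^\omega$ indexed by the pairs $(k,m)$ with $k\in\{\xi\}\times\omega$ and $m\in\omega$. Let $\Gamma$ act on $Y$ coordinatewise. Define $\BBB'$ to be the free product of $\BBB$ with the clopen algebra of $Y$, with the diagonal action. For the new columns, set $x(k,m,C)=\{y\in Y:y(k,m)\in C\}$. Then condition (\ref{equi}) is clear. Condition (\ref{rec}) holds because each clopen subset of $Y$ is fixed by $[k,h,i]$ for all sufficiently large $i$.

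Fix $y_0\in 2^\omega$. Given a tag $u$ whose domain consists of new columns, let
$$
Y_u=\{y\in Y:y(k,m)=u(k)(m)(y_0)\textrm{ for all }k\in\dom(u)\textrm{ and }m\in\omega\}.
$$
These sets are non-empty, $\gamma Y_u=Y_{\gamma u}$, and $Y_u\cap Y_v=Y_{u\cup v}$ whenever $u$ and $v$ are compatible. Since the orbit of $y_0$ is dense, every non-empty clopen subset of $Y$ contains some $Y_u$. So conditions (\ref{inv})--(\ref{dense}) are satisfied by the set $W'$ of all $(b\wedge O,t\cup u,\varepsilon)$ such that $(b,t,\varepsilon)\in W$ and $O$ is a clopen set containing $Y_u$.
\end{proof}

In particular, $\HHH$ adds no sequences of length less than $\kappa$. Given an $\HHH$-generic filter $G$, let $\BBB_G$ be the union of the algebras of the systems in $G$. Each of them is regular in $\BBB_G$. The group $\Gamma$ acts on $\BBB_G$, the name $\dot{x}_k$ is defined for every column $k$, and conditions (\ref{equi})--(\ref{dense}) hold for the union. Our model will be the extension by $\HHH\ast\dot{\BBB}_G$.

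\begin{lemma}\label{capture}
The algebra $\BBB_G$ is ccc in $V[G]$. If $S\in V$ has size less than $\kappa$, then every $\BBB_G$-name for a subset of $S$ is equivalent to a $\BBB$-name in $V$ for some $\Sys\in G$.
\end{lemma}
\begin{proof}
Given uncountably many non-zero elements, use condition (\ref{dense}) to pick a triple of weight less than $1/2$ below each of them. Tags are finite and each site admits countably many values, so two of the tags are compatible by the $\Delta$-system lemma. Now apply condition (\ref{linked}).

It follows that a name for a subset of $S$ is determined by $|S|$ countable maximal antichains. By Lemma \ref{closed}, this family belongs to $V$, and all of its antichains are contained in the algebra of a single system in $G$.
\end{proof}

\section{Martin's Axiom}

\begin{theorem}\label{ma}
The poset $\HHH\ast\dot{\BBB}_G$ forces $\MA^\circ_{<\kappa}$.
\end{theorem}
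\begin{proof}
In the extension, fix a poset $P$ that is $\sigma$-$n$-linked for all $n$, together with fewer than $\kappa$ dense sets. By passing to an elementary substructure, we can assume that the underlying set of $P$ is a cardinal $\mu<\kappa$. For each $n\geq 1$, fix $f_n:\mu\longrightarrow\omega$ with $n$-linked fibers.

By Lemma \ref{capture}, the order of $P$, the functions $f_n$ and the dense sets have $\BBB$-names for some $\Sys\in G$. Their relevant properties are absolute. So, after modifying the names outside of one element of the generic filter, we can assume that $\BBB$ forces these properties. By Lemma \ref{keyma}, it is dense below $\Sys$ that $\BBB'$ adds a filter on $P$ that is generic over the extension by $\BBB$. Such a filter meets the given dense sets.
\end{proof}

A single generic filter for $P$ would destroy the group action. The remedy is to force with all the translates of $P$ at once.

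\begin{lemma}\label{keyma}
Let $\Sys$ be a system, and let $\mu<\kappa$. Assume that $\BBB$ forces that $\dot{P}$ is a poset with underlying set $\mu$, and that $\dot{f}_n:\mu\longrightarrow\omega$ has $n$-linked fibers for each $n\geq 1$. Then there exists $\Sys'\leq\Sys$ such that $\BBB'$ adds a filter on $\dot{P}$ that is generic over the extension by $\BBB$.
\end{lemma}
\begin{proof}
Consider the poset $\PPP$ of all pairs $(b,r)$, where $b\in\BBB^+$ and $r$ is a finite partial function from $\Gamma_a$ into $\mu$. Declare $(b',r')\leq(b,r)$ if $b'\leq b$, $\dom(r')\supseteq\dom(r)$, and $b'$ forces that $r'(\rho)$ extends $r(\rho)$ in $\rho\dot{P}$ for every $\rho\in\dom(r)$. Thus $\PPP$ is $\BBB$ followed by the finite support product of the posets $\rho\dot{P}$, and the factor $\rho=1$ adds the desired filter.

Let $\BBB'$ be the algebra generated by $\PPP$, and identify $b$ with $(b,\varnothing)$. Keep $a$ and $x$ unchanged. The group $\Gamma_a$ acts on $\PPP$ by $\gamma(b,r)=(\gamma b,\gamma r)$, where $(\gamma r)(\gamma\rho)=r(\rho)$. Let $\Gamma$ act through its projection onto $\Gamma_a$.

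To check condition (\ref{rec}), fix $(b,r)$. We can assume that $k\in a\times\omega$ and $h\neq 1$. Then the elements $\gamma=[k,h,i]$ are distinct for distinct $i$. So, for all sufficiently large $i$, the functions $r$ and $\gamma r$ have disjoint domains and $b\wedge\gamma b\neq 0$. Hence $(b,r)$ and $\gamma(b,r)$ are compatible.

Fix $\alpha<\kappa$ that does not appear in the site of any tag from $W$. Let $W'$ consist of $W$ and of all triples
$$
\bigl((b,r),\ t\cup u,\ \varepsilon+1/n\bigr)
$$
such that the following conditions hold.
\begin{itemize}
\item $(b,t,\varepsilon)\in W$ and $n\geq 1$.
\item For each $\rho\in\dom(r)$, the element $b$ forces $(\rho\dot{f}_n)(r(\rho))=j_\rho$ for some $j_\rho\in\omega$.
\item $u$ is the tag that sends $(a,\alpha,\rho)$ to $(n,j_\rho)$ for each $\rho\in\dom(r)$.
\end{itemize}
Conditions (\ref{inv}) and (\ref{dense}) are clear. For condition (\ref{linked}), fix finitely many elements of $W'$ with compatible tags and total weight less than $1$. The corresponding elements $b$ have a non-zero meet $e$. For each $\rho$, the triples such that $\rho\in\dom(r)$ share the same pair $(n,j_\rho)$. Each of them has weight at least $1/n$, so there are fewer than $n$ of them. Therefore $e$ forces that their values $r(\rho)$ have a common extension in $\rho\dot{P}$. Deciding these finitely many extensions gives a lower bound in $\PPP$.
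\end{proof}

\section{Nowhere dense ultrafilters}

Let $\Sys$ be a system, and let $\pi:a\longrightarrow a^\ast\subseteq\lambda$ be a bijection that is the identity on $R=a\cap a^\ast$. Then $\pi$ renames the columns and the tags over $a$, the elements of $\Gamma_a$, and the elements $(c,\alpha)$ of $\BBB$, hence also the $\BBB$-names. We will denote all of these renamings by a star. The resulting system $\Sys^\ast$ is a \emph{copy of $\Sys$ with root $R$}. By condition (\ref{names}), the set $\BBB\cap\BBB^\ast$ consists of those $b\in\BBB$ whose support is contained in $R$, and $b^\ast=b$ for each of them.

\begin{theorem}\label{main}
The poset $\HHH\ast\dot{\BBB}_G$ preserves cofinalities, and it forces $\MA^\circ_{<\kappa}$, $\cccc=\lambda$ and $(\ast)_\kappa$. In particular, there are no nowhere dense ultrafilters and no $\mathrm{P}$-points in the extension.
\end{theorem}
\begin{proof}
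Assume that for each $\xi<\kappa^+$ we are given a system $\Sys_\xi$ such that $\xi\in a_\xi$, and a $\BBB_\xi$-name $\dot{N}_\xi$ for a closed nowhere dense subset of $2^\omega$ (coded by a nice name for a tree). We claim that, for some $\xi\neq\eta$, the systems $\Sys_\xi$ and $\Sys_\eta$ have a common extension whose algebra forces that
\begin{equation}\label{finite}
\dot{x}_{(\xi,0)}^{-1}[\dot{N}_\xi]\cap\dot{x}_{(\eta,0)}^{-1}[\dot{N}_\eta]\textrm{ is finite.}\tag{$\dagger$}
\end{equation}

Since $\kappa^{<\kappa}=\kappa$, we can restrict to a set of $\kappa^+$ indices on which the $a_\xi$ form a $\Delta$-system with root $R$, the sets $a_\xi\setminus R$ have the same size, and $\xi\notin R$. Rename each $a_\xi$ onto one fixed set, using a bijection that is the identity on $R$ and sends $\xi$ to one fixed element. Over a fixed set there are at most $\kappa$ systems, and each of them has at most $\kappa$ nice names for trees. So there exist $\xi\neq\eta$ such that $\Sys_\eta$ is a copy $\Sys_\xi^\ast$ of $\Sys_\xi$ with root $R$, $\pi(\xi)=\eta$ and $\dot{N}_\eta=\dot{N}_\xi^\ast$. The claim now follows from Lemma \ref{key} with $k=(\xi,0)$.

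By Lemma \ref{closed}, any $\kappa^+$ systems can be extended so that the claim applies to them with $\dot{N}_\xi=\varnothing$. Hence $\HHH$ has the $\kappa^+$-cc. Together with Lemma \ref{closed} and Lemma \ref{capture}, this shows that cofinalities are preserved. The axiom $\MA^\circ_{<\kappa}$ holds by Theorem \ref{ma}.

Next, we will show that the functions $x_{(\xi,0)}$ for $\xi<\kappa^+$ witness $(\ast)_\kappa$. Fix a condition $(\Sys,b)$, where we can assume that $b\in\BBB^+$, and fix names for nowhere dense sets $N_\xi$. We can assume that these sets are forced to be closed. By Lemma \ref{closed} and Lemma \ref{capture}, for each $\xi$ there exists $\Sys_\xi\leq\Sys$ such that $\xi\in a_\xi$ and $\Sys_\xi$ forces that the name for $N_\xi$ is equivalent to a $\BBB_\xi$-name $\dot{N}_\xi$. If $\Sys'$ is the common extension given by the claim, then $(\Sys',b)$ extends $(\Sys,b)$ and forces (\ref{finite}).

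Finally, we will compute $\cccc$. The algebra $\BBB_G$ is ccc and has size at most $\lambda^{<\kappa}=\lambda$, so $\cccc\leq\lambda$. Assume, in order to get a contradiction, that some $b\in\BBB_G^+$ forces $\dot{x}_k=\dot{x}_{k'}$ for distinct columns $k$ and $k'$. Fix $h\in T$ without fixed points. By condition (\ref{equi}), the element $[k,h,i]b$ forces $\dot{x}_k(i)=h(\dot{x}_{k'}(i))$. So it is disjoint from $b$ for every $i$, contradicting condition (\ref{rec}). Therefore $\cccc=\lambda$.

The last sentence of the theorem follows from Proposition \ref{star}.
\end{proof}

The following lemma is the heart of the construction. Informally, the generic filter for the copy will be a limit of translates of the generic filter for the original. At every moment, the translation in use keeps the two nowhere dense sets apart.

\begin{lemma}\label{key}
Let $\Sys$ be a system, and let $\Sys^\ast$ be a copy of $\Sys$ with root $R$. Fix a column $k\in(a\setminus R)\times\omega$ and a $\BBB$-name $\dot{N}$ for a closed nowhere dense subset of $2^\omega$. Then there exists $\Sys'\leq\Sys,\Sys^\ast$ such that $\BBB'$ forces that $\dot{x}_k^{-1}[\dot{N}]\cap\dot{x}_{k^\ast}^{-1}[\dot{N}^\ast]$ is finite.
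\end{lemma}
\begin{proof}
Set $a'=a\cup a^\ast$ and $\Delta=\Gamma_{a\setminus R}$. Given $\gamma\in\Gamma_{a'}$, define $\gamma_0,\gamma_1\in\Gamma_a$ by $\gamma_0=\gamma|a$ and $\gamma_1^\ast=\gamma|a^\ast$. Both assignments are homomorphisms, and $\gamma_0|R=\gamma_1|R$. Hence $\gamma_0\Delta\gamma_1^{-1}=\Delta$. For each $m\in\omega$, set
$$
z_m=\lv\dot{x}_k(m)\in\dot{N}\rv.
$$

\smallskip
\noindent\emph{The poset.} Consider a triple $p=(b,c,L)$, where $b,c\in\BBB^+$ and $L$ is a finite subset of $\Gamma_{a'}\times\omega$. We will say that $g\in T$ is \emph{safe for $p$ at $m$} if
$$
b\wedge\gamma_0z_m\wedge\tau(c\wedge\gamma_1z_m)=0
$$
whenever $(\gamma,l)\in L$, $l\leq m$, $\tau\in\Delta$ and $\tau(k,m)=g$. Safety is preserved when $b$ and $c$ are decreased. A \emph{witness} for $p$ is an element $\sigma\in\Delta$ such that $b\wedge\sigma c\neq 0$ and $\sigma(k,m)$ is safe for $p$ at $m$ for every $m\in\omega$.

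Let $\PPP$ be the set of all triples that have a witness. Declare $(b',c',L')\leq(b,c,L)$ if $b'\leq b$, $c'\leq c$ and $L'\supseteq L$. Let $\BBB'$ be the algebra generated by $\PPP$. We will repeatedly use the following observation.
\begin{itemize}
\item[(D)] If $\sigma$ is a witness for $p=(b,c,L)$, $e\in\BBB^+$ and $e\leq b\wedge\sigma c$, then $(e,\sigma^{-1}e,L)$ is an extension of $p$ with witness $\sigma$.
\end{itemize}

Given $\delta\in\Gamma_{a'}$, define
$$
\delta(b,c,L)=(\delta_0b,\delta_1c,\delta L),\qquad\textrm{where }\delta L=\{(\delta\gamma,l):(\gamma,l)\in L\}.
$$
Applying $\delta_0^{-1}$ to the equation that defines safety yields the following.
\begin{itemize}
\item[(S)] $g$ is safe for $\delta p$ at $m$ if and only if $\delta_0(k,m)^{-1}\,g\,\delta_1(k,m)$ is safe for $p$ at $m$.
\end{itemize}
It follows that $\delta_0\sigma\delta_1^{-1}$ is a witness for $\delta p$ whenever $\sigma$ is a witness for $p$. So $\Gamma_{a'}$ acts on $\PPP$ by automorphisms. Let $\Gamma$ act on $\BBB'$ through its projection onto $\Gamma_{a'}$.

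\smallskip
\noindent\emph{The embeddings.} The maps $b\mapsto(b,1,\varnothing)$ and $c^\ast\mapsto(1,c,\varnothing)$ preserve order and incompatibility, and they commute with the actions. They are complete embeddings: by (D), if $\sigma$ is a witness for $(b,c,L)$, then $b\wedge\sigma c$ and $(\sigma^{-1}b\wedge c)^\ast$ are reductions of this condition to $\BBB$ and $\BBB^\ast$ respectively.

If the support of $e\in\BBB^+$ is contained in $R$, then $\Delta$ fixes $e$. In this case, (D) shows that every extension of $(e,1,\varnothing)$ is compatible with $(1,e,\varnothing)$, and vice versa. So the two embeddings agree on $\BBB\cap\BBB^\ast$. Since they preserve supports, they identify no other elements. Therefore we can regard $\BBB$ and $\BBB^\ast$ as regular subalgebras of $\BBB'$.

If $k'$ is a column over $R$, then $\Delta$ fixes each $x(k',m,C)$ by condition (\ref{equi}). So $x$ and $x^\ast$ agree on their common domain. Their union $x'$ satisfies condition (\ref{equi}).

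\smallskip
\noindent\emph{Changing the witness.} Fix $h\in T$. We claim that every condition has an extension $p=(b,c,L)$ with a witness $\sigma$ such that, for some $j\in\omega$ and $g\in T$, the following conditions hold.
\begin{itemize}
\item $(1,j)\in L$.
\item $\sigma(k,m)=g$ for every $m\geq j$.
\item $g$, $h^{-1}g$ and $gh$ are safe for $p$ at every $m\geq j$.
\end{itemize}

First fix a finite $\Phi\subseteq\Gamma_a$. We will show that, for densely many $e\in\BBB^+$, there exists a clopen set $C$ such that $C\cup h[C]\neq 2^\omega$ and
\begin{equation}\label{cover}
e\wedge\gamma z_m\leq x(k,m,C)\quad\textrm{for all }\gamma\in\Phi\textrm{ and all sufficiently large }m.\tag{$\ddagger$}
\end{equation}
Let $g_\gamma$ be the eventual value of the sequence $\gamma(k)$, and let $\dot{M}$ name the closed nowhere dense set $\bigcup_{\gamma\in\Phi}g_\gamma[\gamma\dot{N}]$. Densely many $e$ force that some specific non-empty clopen set $O$ is disjoint from $\dot{M}\cup h[\dot{M}]$. Set $C=2^\omega\setminus(O\cup h^{-1}[O])$. Then $C\cup h[C]$ is disjoint from $O$, and $e$ forces $\dot{M}\subseteq C$. So $\gamma^{-1}e$ forces $\dot{N}\subseteq g_\gamma^{-1}[C]$ for each $\gamma\in\Phi$, hence
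$$
\gamma^{-1}e\wedge z_m\leq x(k,m,g_\gamma^{-1}[C]).
$$
Applying $\gamma$ and using condition (\ref{equi}) gives (\ref{cover}).

Now fix a condition $(b',c',L')$ with witness $\sigma'$. Let $\Phi$ consist of $1$ and of all $\gamma_0$ and $\gamma_1$ such that $\gamma$ appears in $L'$. By the previous paragraph, there exists a non-zero $b\leq b'\wedge\sigma'c'$ such that (\ref{cover}) holds for $b$ with some clopen set $C$, and for $c=(\sigma')^{-1}b$ with some clopen set $D$. Here, both $C\cup h[C]$ and $D\cup h[D]$ are proper subsets of $2^\omega$. Choose $g\in T$ such that
$$
(C\cup h[C])\cap g\bigl[D\cup h[D]\bigr]=\varnothing.
$$
Then $C\cap v[D]=\varnothing$ for each $v\in\{g,h^{-1}g,gh\}$. If $m$ is sufficiently large, $\gamma,\gamma'\in\Phi$, and $\tau\in\Delta$ is such that $\tau(k,m)$ is one of these $v$, it follows that
$$
b\wedge\gamma z_m\wedge\tau(c\wedge\gamma'z_m)\leq x(k,m,C)\wedge x(k,m,v[D])=0.
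$$

Let $g'$ be the eventual value of $\sigma'(k)$. Choose $j$ large enough so that the above holds for all $m\geq j$, $\sigma'(k,m)=g'$ for all $m\geq j$, and $b\wedge\theta b\neq 0$, where $\theta=[k,g(g')^{-1},j]$. The last requirement can be met by condition (\ref{rec}). Set
$$
\sigma=\theta\sigma'\qquad\textrm{and}\qquad p=(b,c,L'\cup\{(1,j)\}).
$$
Then $b\wedge\sigma c=b\wedge\theta b\neq 0$. If $m<j$, then $\sigma(k,m)=\sigma'(k,m)$ is still safe for $p$ at $m$. If $m\geq j$, then $\sigma(k,m)=g$, and all three elements $v$ are safe for $p$ at $m$. This proves the claim.

\smallskip
\noindent\emph{The intersection is finite.} By the claim, it is dense that $(1,j)\in L$ for some $j$. Fix such a condition $(b,c,L)$ with witness $\sigma$, and fix $m\geq j$. By safety, $(b\wedge\sigma c)\wedge z_m\wedge\sigma z_m=0$. So some $e\in\BBB^+$ below $b\wedge\sigma c$ is disjoint from $z_m$ or from $\sigma z_m$. The extension $(e,\sigma^{-1}e,L)$ forces $\dot{x}_k(m)\notin\dot{N}$ in the first case, and $\dot{x}_{k^\ast}(m)\notin\dot{N}^\ast$ in the second. The same argument applies to every extension of $(b,c,L)$. Hence $(b,c,L)$ forces that $\dot{x}_k^{-1}[\dot{N}]\cap\dot{x}_{k^\ast}^{-1}[\dot{N}^\ast]\subseteq j$.

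It remains to verify condition (\ref{rec}) and to define $W'$.

\smallskip
\noindent\emph{Condition (\ref{rec}).} Fix a column $k'\in a'\times\omega$ and $h\in T$. It is enough to consider $p=(b,c,L)$, $\sigma$, $j$ and $g$ as in the claim. Let $\delta=[k',h,i]$. We will show that, for all sufficiently large $i$, the element $\sigma$ is a witness for
$$
q=(b\wedge\delta_0b,\ c\wedge\delta_1c,\ L\cup\delta L),
$$
which is then a common extension of $p$ and $\delta p$.

Assume that $i\geq j$. The element $\delta_0(k,m)^{-1}\sigma(k,m)\delta_1(k,m)$ is equal to $\sigma(k,m)$, unless $m\geq i$ and $k'\in\{k,k^\ast\}$. In the exceptional case, it is equal to $h^{-1}g$ or to $gh$. So it is always safe for $p$ at $m$. By (S), it follows that $\sigma(k,m)$ is safe at $m$ for both $p$ and $\delta p$, hence for $q$.

Now let $e=b\wedge\sigma c$. Set $\theta=\delta_0$ if $k'$ is over $a$, and $\theta=\sigma\delta_1\sigma^{-1}$ otherwise. We have
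$$
e\wedge\theta e\leq(b\wedge\delta_0b)\wedge\sigma(c\wedge\delta_1c).
$$
In fact, if $k'$ is over $a\setminus R$ then $\delta_1=1$. If $k'$ is over $R$ then $\delta_0=\delta_1$ commutes with $\sigma$. If $k'$ is over $a^\ast\setminus R$ then $\delta_0=1$ and $\theta e\leq\sigma\delta_1c$. Since the entries of $\sigma$ are eventually constant sequences, in each case there exist a column $k''$ and $h'\in T$ such that $\theta=[k'',h',i]$ for all sufficiently large $i$. So $e\wedge\theta e\neq 0$ for all sufficiently large $i$, by condition (\ref{rec}) for $\Sys$.

\smallskip
\noindent\emph{The set $W'$.} Let $W_k$ consist of all $(b,s,\varepsilon)$ for which there exists $(b,s_0,\varepsilon)\in W$ such that $s$ is a tag extending $s_0$ and $\dom(s)=\dom(s_0)\cup\{k\}$. Observe that $W\cup W_k$ still satisfies conditions (\ref{inv}) and (\ref{linked}), and that $W_k$ satisfies condition (\ref{dense}). Let $W'$ consist of $W$, of $W^\ast$, and of all triples
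$$
\bigl((b,c,L),\ s\cup t^\ast,\ \varepsilon+\varepsilon'\bigr)
$$
such that the following conditions hold.
\begin{itemize}
\item $(b,c,L)\in\PPP$, $(b,s,\varepsilon)\in W_k$ and $(c,t,\varepsilon')\in W_k$.
\item The tags $s$ and $t^\ast$ are compatible. Equivalently, $s$ and $t$ agree on their common sites over $R$.
\item For every $m\in\omega$, the $m$-th term of the sequence $s(k)t(k)^{-1}$ is safe for $(b,c,L)$ at $m$.
\end{itemize}
Condition (\ref{inv}) follows from (S), because $\delta(s\cup t^\ast)=\delta_0s\cup(\delta_1t)^\ast$ for every $\delta\in\Gamma_{a'}$.

For condition (\ref{dense}), fix $(b,c,L)$ with witness $\sigma$. Pick $(e,s,\varepsilon)\in W_k$ such that $e\leq b\wedge\sigma c$ and $\varepsilon$ is as small as desired. Set $t=\sigma^{-1}s$. Then $(\sigma^{-1}e,t,\varepsilon)\in W_k$, the tags $s$ and $t$ agree over $R$, and $s(k)t(k)^{-1}=\sigma(k)$. So the triple $\bigl((e,\sigma^{-1}e,L),s\cup t^\ast,2\varepsilon\bigr)$ belongs to $W'$.

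For condition (\ref{linked}), fix finitely many elements of $W'$ with compatible tags and total weight less than $1$. Write their first coordinates as $(b_n,c_n,L_n)$ and their tags as $s_n\cup t_n^\ast$. Here, an element of $W$ has $c_n=1$ and $L_n=t_n=\varnothing$, while an element of $W^\ast$ has $b_n=1$ and $L_n=s_n=\varnothing$. The tags $s=\bigcup_ns_n$ and $t=\bigcup_nt_n$ agree on their common sites over $R$. By Lemma \ref{matching}, there exists $\sigma\in\Delta$ such that $s$ and $\sigma t$ are compatible. Conditions (\ref{inv}) and (\ref{linked}) for $W\cup W_k$ yield
$$
\bigwedge_nb_n\wedge\sigma\bigwedge_nc_n\neq 0.
$$
Furthermore, whenever $L_n\neq\varnothing$, the compatibility of $s$ and $\sigma t$ at the column $k$ means that $\sigma(k)=s_n(k)t_n(k)^{-1}$. So $\sigma(k,m)$ is safe for each $(b_n,c_n,L_n)$ at every $m$. Therefore $\sigma$ is a witness for $(\bigwedge_nb_n,\bigwedge_nc_n,\bigcup_nL_n)$, which is the desired lower bound.

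Since $\BBB'$ and $W'$ have size less than $\kappa$, the proof is concluded.
\end{proof}

\begin{question}
Is Martin's Axiom for Knaster posets and $\omega_1$ dense sets consistent with the non-existence of $\mathrm{P}$-points?
\end{question}

By the theorem of Todorcevic mentioned above, the answer becomes negative if all ccc posets are allowed.

\section{$\mathrm{P}$-points and countable dense homogeneity}

\begin{corollary}\label{cardinals}
Assume that $\mathrm{GCH}$ holds, and let $\kappa<\lambda$ be uncountable regular cardinals. Then there exists a cofinality-preserving extension in which
$$
\pppp=\add(\NN)=\dddd=\kappa,\qquad\cccc=\lambda,
$$
and there are no nowhere dense ultrafilters, hence no $\mathrm{P}$-points.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main}. The axiom $\MA^\circ_{<\kappa}$ gives $\kappa\leq\pppp$ and $\kappa\leq\add(\NN)$. Both of these cardinals are at most $\dddd$, and $\dddd\leq\kappa$ by Proposition \ref{star}.
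\end{proof}

In particular, all the cardinals in Cicho\'n's diagram can be larger than any prescribed bound in the absence of $\mathrm{P}$-points. By Ketonen's theorem, the inequality $\dddd<\cccc$ cannot be avoided.

B{\l}aszczyk and Shelah proved that a nowhere dense ultrafilter exists if and only if some atomless $\sigma$-centered poset adds no Cohen reals (see \cite{blsh}). So, in the above model, every atomless $\sigma$-centered poset adds a Cohen real.

We now return to the questions from \cite{mm}. The following result combines theorems of Marciszewski (see \cite{marciszewski}), of Hern\'andez-Guti\'errez and Hru\v{s}\'ak (see \cite{hh}), and of Kunen, Medini and Zdomskyy (see \cite{kmz}).

\begin{theorem}\label{seven}
A filter on a countably infinite set that contains the cofinite sets is completely Baire if and only if it is countable dense homogeneous, if and only if it is a non-meager $\mathrm{P}$-filter.
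\end{theorem}

\begin{corollary}\label{topological}
It is consistent, with $\cccc$ arbitrarily large, that $\MA_\mu(\sigma\textrm{-centered})$ holds for every $\mu$ such that $\mu^+<\cccc$, while no ultrafilter $\UU\subseteq 2^\omega$ is completely Baire, is countable dense homogeneous, or has a countable dense homogeneous $\omega$-power.
\end{corollary}
\begin{proof}
Apply Corollary \ref{cardinals} with $\lambda=\kappa^+$. Since there are no $\mathrm{P}$-points, Theorem \ref{seven} shows that no ultrafilter $\UU$ is completely Baire or countable dense homogeneous. The space $\UU^\omega$ can be identified with a filter on $\omega\times\omega$ that contains the cofinite sets. It is not completely Baire, because it contains a closed copy of $\UU$. So it is not countable dense homogeneous, by Theorem \ref{seven} again.
\end{proof}

Thus the constructions in \cite{mm} need $\MA_\mu(\mathrm{countable})$ up to the very last cardinal $\mu<\cccc$, even if one is willing to assume the $\sigma$-centered version at all smaller cardinals.

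We conclude with two well-known problems that our construction does not settle. The first is discussed in \cite{miller}. Since $\dddd=\omega_1$ implies that there is a $\mathrm{Q}$-point, a positive answer requires a model without $\mathrm{P}$-points in which $\dddd>\omega_1$. Corollary \ref{cardinals} provides such models. However, they satisfy $\pppp=\dddd$, which also yields $\mathrm{Q}$-points.

\begin{question}
Is it consistent that there are neither $\mathrm{P}$-points nor $\mathrm{Q}$-points?
\end{question}

The second problem is from \cite{jmps}. By Theorem \ref{seven}, it asks whether there is a countable dense homogeneous filter in $\mathrm{ZFC}$. In our models there is one, again because $\pppp=\dddd$.

\begin{question}[Just, Mathias, Prikry, Simon]
Does $\mathrm{ZFC}$ prove that there exists a non-meager $\mathrm{P}$-filter?
\end{question}

\end{document}
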